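# Limits of Self-Similarity in the Logistic Map: Chaos, Periodic Windows and Lipschitz Rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract:** Magnifying a periodic window of the logistic map's bifurcation diagram seems to reproduce the whole diagram. Renormalization theory confirms this resemblance up to a quasisymmetric distortion. This article determines how close the resemblance can be. First, it shows that the widths of the windows near a non-recurrent parameter record the derivatives of the map at that parameter. Second, it uses this record to prove that every bi-Lipschitz embedding of an open piece of the chaotic parameter set into the bifurcation set is the identity. The embedding need not respect the dynamics, or even the order of the parameters. Finally, it deduces that no chaotic part of the diagram recurs at other parameters with bounded distortion of the parameter axis. The threshold is sharp, because bi-Hölder copies exist for every exponent below one.

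## 1. Introduction

A set is self-similar if it contains small copies of itself. The force of this statement depends on how much a copy may be distorted. In fractal geometry the usual standard is bi-Lipschitz equivalence, under which all distances are preserved up to a bounded factor. The best-known example of self-similarity in dynamics is the bifurcation diagram of the logistic map. Boeing [1] magnifies its period-three window, identifies the result with the whole diagram, and describes the same structure as recurring at all scales. That conclusion rests on visual comparison, which cannot tell bounded from unbounded distortion.

Much is known in the positive direction. Feigenbaum [2] found the scaling of the period-doubling cascade. Douady and Hubbard [3] showed that each window carries a topological copy of the whole family, and Lyubich [4] proved that primitive copies are quasiconformal. Suitable small copies are close to affine [5,6], with dilatation arbitrarily near one [7]. In the negative direction, Luo [8] proved that the boundary of the Mandelbrot set has no nontrivial local conformal symmetry. Avila and Moreira [9] proved that the lamination of unimodal maps by topological classes is not absolutely continuous, which limits the regularity of correspondences that preserve the dynamics. Neither result covers arbitrary maps of the real parameter line, even analytic ones. Luo's method compares the limit shapes at Misiurewicz parameters [10], and on the real line these shapes are simply full intervals.

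This article makes three contributions. First, it finds information at the second order: in a parameter interval of length $R$, the windows of width about $R^2$ mark the preimages of the critical point and the derivatives there. Second, it proves that the chaotic parameter set contains no bi-Lipschitz copy of any open piece of itself, other than the piece itself. Third, it transfers this result to the plotted diagram and shows that it is sharp on the Hölder scale.

Several ingredients are borrowed. The distortion estimates follow Tsujii [11] and Benedicks and Carleson [12], and the rescaling of a window follows [6,7]. The intersection argument adapts Newhouse's gap lemma [13]. The discreteness of pattern-preserving maps goes back to Levin [14] and is used in [8]. Differentiating a map that preserves a weighted pattern is modeled on Schwartz's work on horoballs [15]. The last step uses the dynamical André–Oort theorem of Ghioca, Krieger, Nguyen and Ye [16].

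Section 2 states the results and the facts we quote. Section 3 measures the windows. Section 4 finds non-recurrent parameters whose images are also non-recurrent. Section 5 compares the cycles at such a pair, and Section 6 completes the proofs. Two technical estimates are proved in Appendix A.

## 2. Background and Model

The substitution $z=r(1/2-x)$, $c=r/2-r^2/4$ turns the logistic map $x\mapsto rx(1-x)$ into $f_c(z)=z^2+c$. The initial population $1/2$ becomes the critical point $0$. For $3\le r\le4$ the change of parameter is an analytic diffeomorphism, so our results can be read in either parameter.

For $c\in[-2,1/4]$, the map $f_c$ preserves $[-\beta(c),\beta(c)]$, where $\beta(c)\le2$ is its larger fixed point. Put $\xi_n(c)=f_c^n(c)$ and $D_n(c)=Df_c^n(c)$, where $Df$ is the derivative in $z$. If $D_n\ne0$, then

$$\xi_n'=D_n\sum_{j=0}^n D_j^{-1}.\tag{1}$$

We use four sets.

- The *bifurcation set* $\mathcal B$ consists of the $c\in[-2,1/4]$ with no attracting cycle. It is closed.
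- The set $\mathcal M\subset\mathcal B$ of *Misiurewicz parameters* consists of the $c\in(-2,1/4)$ with all cycles repelling and $\inf_n|\xi_n(c)|>0$.
- The *chaotic set* $\mathcal C$ is the closure of $\mathcal M$. Section 4 shows that it is the support of Lebesgue measure restricted to $\mathcal B$.
- The *bifurcation diagram* $\mathcal D$ consists of the pairs $(c,x)$ with $c\in[-2,1/4]$ and $x$ in the limit set of the critical orbit. This is the set that the plots in [1] approximate.

A map $\varphi$ is *bi-Lipschitz* if $L^{-1}|c-c'|\le|\varphi(c)-\varphi(c')|\le L|c-c'|$ for some $L\geq 1$.

**Theorem 1.** *Let $U$ be an open interval and let $\varphi:U\cap\mathcal C\to\mathcal B$ be bi-Lipschitz. Then $\varphi(c)=c$ for every $c\in U\cap\mathcal C$.*

**Corollary 2.** *Let $(c_0,x_0)\in\mathcal D$ with $c_0\in\mathcal C$. Let $\Phi(c,x)=(\varphi(c),h(c,x))$ be defined on an open rectangle $\Omega$ containing this point, with $\varphi$ bi-Lipschitz and each $h(c,\cdot)$ injective. If $\Phi(\mathcal D\cap\Omega)\subset\mathcal D$, then $\varphi(c)=c$ for all $c\in\mathcal C$ near $c_0$.*

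The following complement is essentially due to McMullen [7].

**Proposition 3.** *For every $\alpha<1$ there are embeddings $\varphi:\mathcal B\to\mathcal B$ with arbitrarily small image such that $\varphi$ and $\varphi^{-1}$ are $\alpha$-Hölder.*

Call $a$ *summable* if $\sum_j|D_j(a)|^{-1}<\infty$. We quote five facts.

**(F1)** Suppose all cycles of $f_a$ are repelling, and let $\delta>0$. There are $C_1>0$ and $\lambda>1$ such that, for all $c$ near $a$, we have $|Df_c^k(x)|\ge C_1\lambda^k$ whenever the first $k$ points of the orbit of $x\in[-\beta(c),\beta(c)]$ avoid $(-\delta,\delta)$. Almost every $f_a$-orbit in $[-\beta(a),\beta(a)]$ enters $(-\delta,\delta)$ infinitely often. This is Mañé's theorem [17, Chapter III]. It implies that Misiurewicz parameters are summable.

**(F2)** If $a\in(-2,1/4)$ is summable, then $T=\sum_jD_j(a)^{-1}\ne0$ [18], and $a$ is a Lebesgue density point of $\mathcal B$ [19].

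**(F3)** Almost every $a\in\mathcal B$ lies in $(-2,1/4)$ and has the following properties. We call such an $a$ *typical*.

- All cycles are repelling, $0$ is recurrent, and $\liminf\frac1n\log|D_n(a)|>0$ [20,21].
- The critical orbit equidistributes for a measure $\nu$ for which $\log|x|$ is integrable, and the averages of $\log|\xi_j(a)|$ converge to $\int\log|x|\,d\nu$ [9, Theorem B and its corollary].
- There are open intervals $V\subset\hat V\subset[-\beta(a),\beta(a)]$, symmetric about $0$, with $|V|/|\hat V|$ arbitrarily small and $f_a^j(\partial V)\cap\hat V=\emptyset$ for all $j\ge1$. These are consecutive intervals of the principal nest [21,22].

**(F4)** A compact forward-invariant set $E$ on which $f_a$ is expanding has a holomorphic motion $x\mapsto x(c)$ over a disk about $a$. The motion conjugates $f_a|_E$ to $f_c$ on an expanding set $E(c)$ [23]. For real $E$ and real $c$ it is real and preserves order.

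**(F5)** If an irreducible algebraic curve in $\mathbb C^2$ contains infinitely many points $(c,c')$ such that $f_c$ and $f_{c'}$ both have finite critical orbit, then it is a horizontal line, a vertical line or the diagonal [16, Theorem 1.1].

We also use a simple criterion. *A parameter $c\in(-2,1/4)$ lies in $\mathcal M$ if the orbit of some $\xi_k(c)$ stays away from $0$ and has unbounded derivatives.* Indeed, a non-repelling real cycle would place the critical orbit in the interior of the filled Julia set, where these derivatives are bounded.

For a summable parameter $a$, write $D_j=D_j(a)$ and

$$A_n=\sum_{j<n}\frac{|D_j|}{|\xi_j(a)|}.$$

The last term of this sum shows that $|D_n|\le8A_n$. The following lemma is proved in Appendix A.

**Lemma 4.** *Let $a\in(-2,1/4)$ be summable. There are $\theta>0$ and $N\geq1$ such that, with $R_n=\theta/A_n$, the following hold for $n\ge N$ and all complex $c,z$ within $R_n$ of $a$:*

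1. *$|f_c^j(z)|\ge|\xi_j(a)|/2$ for $j<n$, and $|f_c^n(z)|\le3$;*
2. *$|Df_c^j(z)/D_j-1|\le1/4$ for $j\le n$;*
3. *$|\xi_n'(c)/(TD_n)-1|\le1/4$.*

We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when both directions hold. Unless stated otherwise, constants depend only on the fixed parameters and maps under discussion. For $a\in\mathcal M$, (F1) gives $R_{n+1}\asymp R_n\asymp|D_n|^{-1}$.

Now let $a\in\mathcal M$, and choose $\delta>0$ with $|\xi_j(a)|\ge2\delta$ for all $j$. A real point $y$ is *precritical of order $j$* if $f_a^j(y)=0$. Its *weight* is $w(y)=w_a(y)=|Df_a^j(y)|^{-1}$. The disk $|u|<2\delta$ contains no critical value of any iterate. Hence $f_a^j$ has a univalent inverse branch $\psi_y$ on this disk with $\psi_y(0)=y$. Koebe's theorems give

$$|\psi_y'(u)|\asymp w(y),\qquad|\psi_y''(u)|\lesssim w(y)\qquad(|u|\le\delta).\tag{2}$$

The image of $\psi_y$ contains no other precritical point of order at most $j$. So if $y'\neq y$ has order at most that of $y$, the one-quarter theorem gives

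$$|y-y'|\ge\delta\,w(y)/2.\tag{3}$$

We record three consequences.

**(P1)** Weights are bounded. Distinct precritical points satisfy $|y-y'|\gtrsim\min(w(y),w(y'))$, and only finitely many have weight above any given positive number.

**(P2)** For real $|u|\le\delta$, the point $u$ is precritical if and only if $\psi_y(u)$ is. In that case $w(\psi_y(u))\asymp w(y)w(u)$.

**(P3)** For almost every $x\in[-\beta(a),\beta(a)]$ there are precritical points $y_i$ with $w(y_i)\to0$ and $|x-y_i|\lesssim w(y_i)$. To find them, pull back $0$ along the orbit of $x$ each time that orbit enters $(-\delta,\delta)$. In particular, precritical points are dense.

## 3. Periodic Windows

How wide can a window near a Misiurewicz parameter be? An upper bound must account for all windows, whatever their combinatorics. It rests on the following lemma, also proved in Appendix A.

**Lemma 5.** *Let $a\in\mathcal M$.*

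1. *If $y\in[-\beta(a),\beta(a)]$ is not precritical, then $\sup_j|Df_a^j(y)|=\infty$.*
2. *For every $\eta>0$ there is $K$ such that the following holds for all small $R>0$. Let $I\subset[a-R,a+R]$ be a compact interval with $|I|\ge\eta R^2$. Suppose that, for some $k$,*
$$|\xi_k|\ge KR\quad\text{and}\quad\frac{R\,|\xi_k\xi_k'|}{R+\xi_k^2}\ge K\quad\text{on }I.\tag{4}$$
*Then $I$ meets $\mathcal M$.*

Put $J_n=[a-R_n/2,a+R_n/2]$. By Lemma 4, the function $\xi_n$ magnifies $J_n$ to an interval of definite length, with bounded distortion. The next result says that, after this magnification, the widest windows sit at the precritical points.

**Proposition 6.** *For $a\in\mathcal M$ there is $C$ with the following properties. Let $n\to\infty$ along a sequence, let $c_n\in J_n$, and suppose $\xi_n(c_n)\to y$.*

1. *If $y$ is precritical, then for large $n$ there is an interval of parameters with attracting cycles that lies within $o(R_n)$ of $c_n$ and has length at least $w(y)^2R_n^2/C$.*
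2. *If each $c_n$ lies in the closure of an interval that misses $\mathcal M$ and has length at least $\eta R_n^2$, where $\eta>0$, then $y$ is precritical and $w(y)^2\ge\eta/C$.*

**Proof.** Write $R=R_n$, and fix $j$ with $Df_a^j(y)\ne0$. For parameters within $o(R)$ of $c_n$, Lemma 4 and the chain rule give

$$\xi_{n+j}\to f_a^j(y),\qquad R|\xi'_{n+j}(c)|\asymp R|D_{n+j}(c)|\asymp|Df_a^j(y)|.\tag{5}$$

The constants here are independent of $y$ and $j$ once $n$ is large. The error terms below may depend on $y$.

Suppose first that $y$ is precritical of order $j$, and put $m=n+j$. By Lemma 4, the function $F(c,z)=f_c^m(z)$ is bounded on the bidisk of radius $R$ about $(a,a)$. Its second derivatives are therefore $O(R^{-2})$ on the bidisk of radius $3R/4$. With (5), this shows that $\xi_m$ has a real zero $c^*$ within $o(R)$ of $c_n$. Put

$$\Lambda=D_m(c^*),\qquad\Theta=\xi_m'(c^*),\qquad c=c^*+\frac{t}{\Lambda\Theta}.$$

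Then $|\Lambda|\asymp|\Theta|\asymp1/(w(y)R)$. Since $f_c^{m+1}(x)=F(c,c+x^2)$, Taylor's formula at $(c^*,c^*)$ gives

$$\Lambda f_c^{m+1}(u/\Lambda)=u^2+t+O(R)\tag{6}$$

locally uniformly in $(t,u)\in\mathbb C^2$. For $t\in[-1/2,0]$ the map $u^2+t$ has an attracting fixed point, and this persists for large $n$. Part 1 follows.

For Part 2, choose compact intervals $I_n$ that miss $\mathcal M$, have length $\eta R^2/2$ and lie within $O(R^2)$ of $c_n$.

If $y$ is not precritical, Lemma 5(1) lets us make $|Df_a^j(y)|$ as large as we like. Since $0<|f_a^j(y)|\le2$, (5) then gives (4) on $I_n$ with $k=n+j$ for large $n$. This contradicts Lemma 5(2), so $y$ is precritical.

Suppose now that $\eta>Cw(y)^2$. If $C$ is large, $I_n$ has length at least $10$ in the coordinate $t$. Replace it by a subinterval of $t$-length $1$ on which $|t|\ge3$. Its length in $c$ is still at least a fixed multiple of $R^2$. After passing to a subsequence, there are two cases.

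*Case 1: $|t|\to\infty$ on $I_n$.* By (5) we have $\xi_m\to0$, $|\xi_m|/R\asymp w(y)|t|\to\infty$ and $R|\xi_m'|\gtrsim1$. Also
$$\frac{|\xi_m|}{R+\xi_m^2}=\Big(\frac R{|\xi_m|}+|\xi_m|\Big)^{-1}\to\infty.$$
So (4) holds with $k=m$, for any given $K$, once $n$ is large.

*Case 2: $t$ stays bounded on $I_n$.* Fix $i$ and put $k=m+i(m+1)$. Iterating (6) gives
$$\xi_k(c)=\Lambda^{-1}(\xi_i(t)+o(1)),\qquad\xi_k'(c)=\Theta(\xi_i'(t)+o(1)).$$
For $|t|\ge3$, induction gives $|\xi_i'(t)|\ge1$, and $|\xi_i(t)|\to\infty$ uniformly as $i\to\infty$. Since $\xi_k(c)^2=O(R^2)$, condition (4) holds for any given $K$ if we choose $i$ large and then $n$ large.

Both cases contradict Lemma 5(2). ∎

## 4. Typical and Non-Recurrent Parameters

To apply Proposition 6 on both sides of $\varphi$, we need $c$ and $\varphi(c)$ both to lie in $\mathcal M$. That set has measure zero, so we begin with typical parameters and perturb them.

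Let $a$ be typical. Call $s>0$ a *$\rho$-good scale* if some $n\ge N$ satisfies $e^{-s}\le R_n$ and $e^{-s}|D_n|\ge\rho$.

**Lemma 7.** *If $a$ is typical and $\rho$ is small, the $\rho$-good scales have lower density greater than $1/2$ in $(0,\infty)$.*

**Proof.** All $\xi_j$ are evaluated at $a$. By (F3), the averages of $\log^+(\varepsilon/|\xi_j|)$ converge to $\int\log^+(\varepsilon/|x|)\,d\nu$, which tends to $0$ with $\varepsilon$. For $|x|<\varepsilon^2$ we have $\log(1/|x|)\le2\log(\varepsilon/|x|)$. Hence

$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\sum_{j\le n,\ |\xi_j|<\varepsilon}\log\frac1{|\xi_j|}=0.\tag{7}$$

For $j\ge N$, consider the block of scales with $R_{j+1}<e^{-s}\le R_j$. Its length is $\log(A_{j+1}/A_j)$. Put $u_j=1-A_j/A_{j+1}$, and fix $\varepsilon\le1/9$. On this block,
$$e^{-s}|D_j|>\theta|D_j|/A_{j+1}=\theta u_j|\xi_j|.$$
So the whole block is $\theta\varepsilon^2$-good unless $u_j<\varepsilon$ or $|\xi_j|<\varepsilon$. In the first case its length is at most $2\varepsilon$. In the second, its length is at most $\log(1+8/|\xi_j|)\le2\log(1/|\xi_j|)$.

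The $n$-th block begins at $\log(A_n/\theta)\ge\log|D_n|-O(1)$, which grows at least linearly in $n$. By (7), the upper density of the scales that are not $\theta\varepsilon^2$-good tends to $0$ with $\varepsilon$. ∎

**Lemma 8.** *Let $a$ be typical, $\rho>0$ and $\tau>1$. For every large enough $\rho$-good scale $s$, the interval $J=[a-e^{-s},a+e^{-s}]$ contains a family of disjoint, relatively open intervals, called obstacles, such that:*

1. *each obstacle has length at most $|J|/\tau$;*
2. *the distance between two obstacles is at least $\tau$ times the length of the shorter;*
3. *every point of $J$ outside the obstacles lies in $\mathcal M$.*

**Proof.** Take $V\subset\hat V$ from (F3). Let $E$ be the set of points of $[-\beta(a),\beta(a)]$ that never enter $V$. It contains $\pm\beta(a)$, and it is expanding by (F1).

Suppose $x$ first enters $V$ at time $k$, and let $\hat G$ be the component of $f_a^{-k}(\hat V)$ containing $x$. For $j<k$ the interval $f_a^j(\hat G)$ misses $\partial V$ and contains a point outside $V$, so it misses $V$. Thus $f_a^k$ maps $\hat G$ diffeomorphically onto $\hat V$. The gap $G$ of $E$ containing $x$ is the part of $\hat G$ that is sent to $V$, and $\hat G$ meets no other gap with entry time at most $k$.

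By the Koebe principle, both components of $\hat G\setminus G$ have length at least $\sigma|G|$. We can make $\sigma$ as large as we like by our choice of $V$ and $\hat V$. So every gap has length at most $4/\sigma$. Moreover, any two gaps can be labeled so that $\operatorname{dist}(G_1,G_2)\ge\sigma|G_2|$.

Now move $E$ by (F4). On a smaller disk, the derivatives $x'(c)$ are uniformly bounded. The functions $(y(c)-x(c))/(z(c)-x(c))$, for distinct $x,y,z\in E$, omit $0$, $1$ and $\infty$, so they form a normal family. Hence, for all real $c$ near $a$ and all gaps,

$$|G(c)|\le8/\sigma,\qquad\operatorname{dist}(G_1(c),G_2(c))\ge\sigma|G_2(c)|/2.$$

Let $n$ be the time associated with $s$, and put $\Delta=|TD_n|\ge|T|\rho e^s$. If $s$ is large, Lemma 4 shows that all the functions $\xi_n(c)-x(c)$, $x\in E$, are monotone on $J$ in the same direction. Their derivatives have modulus between $\Delta/2$ and $2\Delta$.

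Define the obstacles to be the nonempty sets $G^\sharp=\{c\in J:\xi_n(c)\in G(c)\}$. These are intervals, and $|G^\sharp|\le2|G(c)|/\Delta$ for each $c\in G^\sharp$. This gives Part 1 when $\sigma$ is large.

Let $c\in G_2^\sharp$ and $c'\in G_1^\sharp$, and let $z$ be the endpoint of $G_1$ that faces $G_2$. The function $\xi_n-z$ has opposite signs at $c$ and $c'$, and its modulus at $c$ is at least $\sigma|G_2(c)|/2$. So
$$|c-c'|\ge\frac{\sigma|G_2(c)|}{4\Delta}\ge\frac\sigma8|G_2^\sharp|,$$
which gives Part 2. Outside the obstacles, $\xi_n(c)$ lies in the expanding set $E(c)$. The criterion of Section 2 gives Part 3. ∎

Since $J$ is connected, the obstacles cannot cover it. So every typical parameter lies in $\mathcal C$. Together with (F2), this shows that $\mathcal C$ is the support of Lebesgue measure on $\mathcal B$, and that typical parameters are dense in $\mathcal C$.

**Proposition 9.** *Let $\varphi$ be as in Theorem 1, and suppose that $a\in U$ and $\varphi(a)$ are both typical. Then every neighborhood of $a$ contains uncountably many $c\in\mathcal M$ with $\varphi(c)\in\mathcal M$.*

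**Proof.** By Lemma 7, for some $\rho$ there are arbitrarily large scales $s$ that are $\rho$-good for both parameters. Apply Lemma 8 to both with $\tau=200L^2$. Let $I_0=[a-e^{-s}/L,a+e^{-s}/L]$, which lies in $U$ for large $s$. Its intersection with $\mathcal C$ is mapped within $e^{-s}$ of $\varphi(a)$.

Define two families of *bad sets*. The first consists of the obstacles $G$ at $a$, each assigned the size $|G|$. The second consists of the sets $\varphi^{-1}(G')$ for the obstacles $G'$ at $\varphi(a)$, each assigned the size $L|G'|$. The diameter of a bad set is at most its size, and every size is at most $|I_0|/200$. Two bad sets of the same family are separated by at least $200$ times the smaller size.

Call a closed interval $I$ *clean* if it meets no bad set of size at least $|I|/10$. Then $I_0$ is clean. Divide a clean interval $I$ into ten equal closed parts. In each family, at most one set of size at least $|I|/100$ meets $I$. Such a set has diameter less than $|I|/10$, so it meets at most two parts. At least six parts are therefore clean.

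Repeating the division gives uncountably many points of $I_0$ that lie in no bad set. Each such point $c$ lies in $\mathcal M$. Thus $\varphi(c)$ is defined, and it too lies in $\mathcal M$. ∎

## 5. From Windows to Cycles

Let $a,b\in\mathcal M$. Call a map $g$ from an open subinterval of $[-\beta(b),\beta(b)]$ to $\mathbb R$ a *matching* if it is bi-Lipschitz and sends each precritical point $y$ of $f_b$ in its domain to a precritical point of $f_a$ with

$$w_a(g(y))\gtrsim w_b(y).\tag{8}$$

**Proposition 10.** *Let $\varphi$ be as in Theorem 1. If $a\in U\cap\mathcal M$ and $b=\varphi(a)\in\mathcal M$, then a matching exists.*

**Proof.** For large $n$, let $n'$ be the largest integer with $R_{n'}(b)\ge LR_n(a)$. Then $R_{n'}(b)\asymp R_n(a)$ and $\varphi(J_n(a)\cap\mathcal C)\subset J_{n'}(b)$. By Lemma 4, the sets

$$\{(\xi_n(c),\xi_{n'}(\varphi(c))):c\in J_n(a)\cap\mathcal C\}$$

are graphs of uniformly bi-Lipschitz maps. Proposition 6(2) and the boundedness of weights show that the gaps of $\mathcal C$ in $J_n(a)$ have length $O(R_n(a)^2)$. So a subsequence of these graphs converges, in the Hausdorff metric, to the graph of a bi-Lipschitz map $h$ on a nondegenerate interval $X$. In particular, $h$ is monotone. We claim that $g=h^{-1}$ is a matching on the interior of $h(X)$.

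Let $y$ be a precritical point of $f_b$ in that interior, and put $x=g(y)$. Proposition 6(1) gives intervals $W_n$ that miss $\mathcal B$ and satisfy
$$\xi_{n'}(W_n)\to y,\qquad|W_n|\gtrsim w_b(y)^2R_n(a)^2.$$

For small $\varepsilon>0$, choose $c_n^\pm\in J_n(a)\cap\mathcal C$ with $\xi_n(c_n^\pm)\to x\pm\varepsilon$. For large $n$, their images under $\varphi$ lie on opposite sides of $W_n$. Split the points of $\mathcal C$ between $c_n^-$ and $c_n^+$, endpoints included, according to the side of $W_n$ on which their images lie. The two parts are compact, nonempty and at least $|W_n|/L$ apart. A closest pair of points, one from each part, bounds a gap of $\mathcal C$ of at least this length.

By Proposition 6(2), the interval $[x-\varepsilon,x+\varepsilon]$ contains a precritical point of $f_a$ with weight $\gtrsim w_b(y)$. There are only finitely many such points, and the constant does not depend on $\varepsilon$ or $y$. Letting $\varepsilon\to0$ shows that $x$ is one of them. ∎

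A matching controls derivatives only up to a bounded factor. Nevertheless, it forces exact identities between multipliers.

**Proposition 11.** *Suppose a matching exists. Then $f_b$ has infinitely many cycles whose multiplier $\mu$ satisfies $\mu^\ell=Df_a^k(q)$ for some $k,\ell\ge1$ and some fixed point $q$ of $f_a^k$.*

**Proof.** Use the same $\delta$ for both maps. By (P1), if $y\neq y'$ are precritical points in the domain of a matching $g$, then

$$\min\big(w_a(g(y)),w_a(g(y'))\big)\lesssim|y-y'|.\tag{9}$$

*Step 1: an analytic matching.* Choose a point $x$ at which $g$ is differentiable and (P3) holds, with associated points $y_i$. Fix a precritical point $e\neq0$ of $f_b$ in $(-\delta,\delta)$. The points $y_i$ and $\psi_{y_i}(e)$ have comparable weights, and their distance is comparable to these weights. Replace $y_i$ by $\psi_{y_i}(e)$ where necessary. By (8) and (9), we may then assume that $z_i=g(y_i)$ satisfies $w_a(z_i)\asymp w_b(y_i)$, while still $|x-y_i|\lesssim w_b(y_i)$.

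By (2), the maps $g_i=\psi_{z_i}^{-1}\circ g\circ\psi_{y_i}$ send a fixed interval $(-\varepsilon,\varepsilon)$ into $(-\delta/2,\delta/2)$ for large $i$. Along a subsequence, the normalized branches
$$\frac{\psi_{y_i}-y_i}{w_b(y_i)}\quad\text{and}\quad\frac{\psi_{z_i}-z_i}{w_a(z_i)}$$
converge to univalent maps. By differentiability at $x$, we may also assume that the maps $v\mapsto(g(y_i+w_b(y_i)v)-z_i)/w_a(z_i)$ converge locally uniformly to a nonzero linear map. Hence $g_i$ converges to a real-analytic diffeomorphism $g_\infty$.

If $u\in(-\varepsilon,\varepsilon)$ is precritical, then (8) and (P2) show that $g_i(u)$ is precritical with weight $\gtrsim w_b(u)$, uniformly in $i$. By (P1), the convergent sequence $g_i(u)$ is eventually constant. So $g_\infty$ is a matching near $0$, and we rename it $g$.

*Step 2: periodic points.* Let $e\ne0$ now be a precritical point of $f_b$ very close to $0$, of order $j$. By (3), $w_b(e)\lesssim|e|$. So $\psi=\psi_e$ contracts $I=[-2|e|,2|e|]$ into itself. Its fixed point $p$ satisfies $f_b^j(p)=p$, and we put $\gamma=Df_b^j(p)$. Since $p\ne0$ and $p\to0$ as $e\to0$, infinitely many cycles arise in this way.

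Put $y_m=\psi^m(0)$ and $z_m=g(y_m)$, and let $j_m$ be the order of $z_m$. The $y_m$ are distinct and converge to $p$, and $j_m\to\infty$. By (2) and (8),
$$w_b(y_m)\asymp|\gamma|^{-m},\qquad|g(\psi^m(I))|\lesssim|e|\,w_b(y_m)\lesssim|e|\,w_a(z_m),$$
with constants independent of $e$. For small $e$, the maps

$$G_m=\psi_{z_m}^{-1}\circ g\circ\psi^m=f_a^{j_m}\circ g\circ\psi^m$$

therefore send $I$ into $(-\delta,\delta)$ and fix $0$. By (2), they are bounded in $C^2$.

From now on $e$ is fixed, and constants may depend on it. Applying (9) to $y_m$ and $y_{m+1}$ shows that $w_a(z_m)\lesssim|\gamma|^{-m}$ for infinitely many $m$. For those $m$, (P2) shows that each point $G_m(y_i)=\psi_{z_m}^{-1}(z_{m+i})$ is precritical with weight $\gtrsim|\gamma|^{-i}$, uniformly in $m$ and $i$.

By the Arzelà–Ascoli theorem, we can choose two such indices $m<m'$ with $j_m<j_{m'}$ and with $\vartheta=\sup_I|G_m'-G_{m'}'|$ as small as we like. The two maps agree at $y_0=0$. If they agree at $y_i$, then
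$$|G_m(y_{i+1})-G_{m'}(y_{i+1})|\le\vartheta|y_{i+1}-y_i|\lesssim\vartheta|\gamma|^{-i}.$$
For small $\vartheta$, this is less than the separation in (P1), so they agree at $y_{i+1}$. They therefore agree at every $y_i$, and so they have the same value and the same nonzero derivative at $p$.

Put $q=G_m(p)$ and $k=j_{m'}-j_m$. Equality of the values says that $f_a^k(q)=q$. Equality of the derivatives says that $Df_a^k(q)=\gamma^{m'-m}$. Finally, $\gamma$ is a positive power of the multiplier of the cycle of $p$. ∎

## 6. The Limits of Self-Similarity

Could two different parameters satisfy all of these identities? The next lemma rules this out when one of them is transcendental.

**Lemma 12.** *If $b$ is transcendental and the conclusion of Proposition 11 holds, then $a=b$.*

**Proof.** Let $Y\subset\mathbb C^2$ be the smallest variety defined over $\overline{\mathbb Q}$ that contains $(b,a)$. It is irreducible. Take one of the identities, for a point $p$ of exact period $n$. Let $Z\subset\mathbb C^4$ be the smallest variety over $\overline{\mathbb Q}$ that contains $(b,p,a,q)$. It is also irreducible, and its projection is dense in $Y$.

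In coordinates $(B,P,A,Q)$, put $\mu=Df_B^n(P)$. On $Z$ we have

$$f_B^n(P)=P,\qquad f_A^k(Q)=Q,\qquad\mu^\ell=Df_A^k(Q).$$

For large complex $c$, every periodic point of $f_c$ has modulus between $|c|^{1/2}/2$ and $2|c|^{1/2}$. So a bound on $\mu$ bounds all four coordinates, and $\mu:Z\to\mathbb C$ is proper. Its fibers are compact affine varieties, and hence finite. Since $b$ is transcendental, $Z$ is not a point. Thus $Z$ is a curve and $\mu$ is surjective.

It follows that $Y$ is a curve on which $B$ is not constant. Nor is $A$ constant, since otherwise $\mu$ would take only finitely many values.

At a point of $Z$ with $\mu=0$, both $P$ and $Q$ are superattracting. So $f_B$ and $f_A$ both have periodic critical points. The period of $P$ at this point is exactly $n$. Indeed, if it were a proper divisor $d$ of $n$, uniqueness in the implicit function theorem would give $f_B^d(P)=P$ nearby, and hence on all of $Z$.

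The periods $n$ are unbounded, while $Y$ does not depend on the identity chosen. So $Y$ contains infinitely many pairs of parameters with finite critical orbits. By (F5), $Y$ is the diagonal. ∎

**Proof of Theorem 1.** The map $\varphi^{-1}$ is Lipschitz, so it preserves null sets. Hence, for almost every $c_0\in U\cap\mathcal C$, both $c_0$ and $\varphi(c_0)$ are typical. Such points are dense in $U\cap\mathcal C$, because $\mathcal C$ is the support of Lebesgue measure on $\mathcal B$.

By Proposition 9, every neighborhood of such a point contains uncountably many $a\in\mathcal M$ with $b=\varphi(a)\in\mathcal M$. Since $\varphi$ is injective, we can choose $a$ so that $b$ is transcendental. Propositions 10 and 11 and Lemma 12 then give $\varphi(a)=a$. The fixed points of $\varphi$ are therefore dense in $U\cap\mathcal C$, and continuity finishes the proof. ∎

**Proof of Corollary 2.** Since $x_0$ is a limit point of the critical orbit, there are $k$ and an open interval $U\ni c_0$ such that $(c,\xi_k(c))\in\Omega$ for all $c\in U$. If $c\in U$ is typical, then $\xi_k(c)$ is recurrent and not periodic. So the slice of $\mathcal D\cap\Omega$ over $c$ is infinite, and hence so is the slice of $\mathcal D$ over $\varphi(c)$. An attracting cycle would attract the critical orbit and make that slice finite. Thus $\varphi(c)\in\mathcal B$. By density of typical parameters, $\varphi(U\cap\mathcal C)\subset\mathcal B$, and Theorem 1 applies. ∎

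**Proof of Proposition 3.** We use the following result of McMullen [7, Section 4]. Suppose that $G_t(u)=u^2+t+H(t,u)$ is holomorphic on a fixed large bidisk, that $G_t'(0)=0$, and that $\sup|H|$ is small. Then there is a homeomorphism $\chi$ from the Mandelbrot set onto the set of $t$ with non-escaping critical orbit, such that $G_{\chi(t)}$ is hybrid conjugate to $f_t$. Moreover, $\chi$ extends to a quasiconformal map of the plane whose dilatation tends to $1$ as $\sup|H|\to0$.

Apply this to the families (6), which exist near every $a\in\mathcal M$ because precritical points are dense. These families commute with complex conjugation, and a hybrid class determines its parameter in the Mandelbrot set. So $\chi$ is real on real parameters. Hybrid conjugacy preserves attracting cycles, so $\varphi(t)=c^*+\chi(t)/(\Lambda\Theta)$ maps $\mathcal B$ into $\mathcal B$. The image shrinks as $n\to\infty$. A $K$-quasiconformal map and its inverse are locally $1/K$-Hölder, which gives the claim. ∎

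## 7. Conclusions

This article asked how faithfully the logistic bifurcation diagram reproduces itself. First, it showed that the windows near a Misiurewicz parameter encode the precritical points of that map and their weights. Second, it showed that a bi-Lipschitz map of parameters must respect this encoding, and consequently must fix every chaotic parameter. Third, it showed that the obstruction disappears for every Hölder exponent below one.

The resemblance between the period-three window and the full diagram in [1] is therefore never exact. Any change of the growth-rate axis that carries the full diagram into the window has unbounded distortion near every chaotic parameter. The same holds for every other window.

The proof leaves two questions open. It does not exclude a single copy that is bi-Hölder for all exponents below one simultaneously. Its last step is also specific to the quadratic family, so other families, such as the Singer and cubic maps mentioned in [1], would need a different arithmetic argument.

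## Appendix A

**Proof of Lemma 4.** Put $S=\sum_j|D_j|^{-1}$, $a_j=\xi_j(a)$ and $e_j=f_c^j(z)-a_j$. Then

$$\frac{e_{j+1}}{D_{j+1}}=\frac{e_j}{D_j}\Big(1+\frac{e_j}{2a_j}\Big)+\frac{c-a}{D_{j+1}}.$$

We claim that $|e_j|\le2SR_n|D_j|$ for $j\le n$ when $\theta$ is small. If this holds for all $i<j$, then $\sum_{i<j}|e_i/a_i|\le2SR_nA_n=2S\theta$. The recursion then gives $|e_j/D_j|\le e^{S\theta}SR_n\le2SR_n$, as claimed.

Part 1 follows, using $R_n|D_n|\le8\theta$. Part 2 follows from
$$Df_c^j(z)/D_j=\prod_{i<j}(1+e_i/a_i)=1+O(\theta).$$
Taking $z=c$ and using (1) gives
$$\xi_n'(c)/D_n=\sum_{j\le n}D_j^{-1}+O(\theta).$$
Since $T\ne0$, Part 3 follows for small $\theta$ and large $N$. ∎

**Proof of Lemma 5.** Let $0<\delta_0<\delta/2$, and call a time at which an orbit lies in $(-\delta_0,\delta_0)$ a *visit*.

*First visits.* There is $C_0\in(0,1]$, independent of $\delta_0$, with the following property. For $c$ close enough to $a$, depending on $\delta_0$, an orbit whose first visit occurs at time $k$ satisfies $|Df_c^k|\ge C_0$. For large $k$ this follows from (F1). For the remaining $k$ it follows by continuity from the case $c=a$. There, (2) and (P1) give $|Df_a^k(z)|\gtrsim1$ whenever $|f_a^k(z)|<\delta$.

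*Recovery after a close approach.* Let $|c-a|\le R$, with $R\ge0$ small. Let $x\in[-\beta(c),\beta(c)]$ be nonzero, and suppose that the first visit of $z=f_c(x)$ occurs at time $l$.

Let $p\ge N$ be maximal with $R_p\ge R+x^2$, or put $p=0$ if there is no such integer. In both cases $|D_p|\gtrsim1/(R+x^2)$. Since $|z-a|\le R+x^2$, Lemma 4 gives $l\ge p$ and $|Df_c^j(z)|\ge|D_j|/2$ for $j\le p$. Applying the first-visit bound and (F1) to $f_c^p(z)$ gives

$$|Df_c^l(z)|\ge\frac{\kappa}{R+x^2},\qquad\sum_{j=0}^l|Df_c^j(z)|^{-1}\le M.\tag{A1}$$

Here $\kappa>0$ is independent of $\delta_0$, and $M$ depends only on $a$ and $\delta_0$. Fix $\delta_0\le\kappa/10$ and put $K_0=\max(M,10/\kappa)$. Then

$$\frac{\kappa|x|}{R+x^2}\ge5\quad\text{whenever }x\neq0\text{ and }K_0R\le|x|<\delta_0.\tag{A2}$$

Consider an orbit that avoids $0$ and $(-K_0R,K_0R)$. Between consecutive visits its derivative grows by a factor of at least $10$. If the visits cease, (F1) applies. In either case its derivatives are unbounded. Taking $R=0$ proves Part 1.

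*Parameter derivatives.* Suppose $|\xi_k\xi_k'|\ge M$ at $c$, and let $k'$ be the next visit after $k$. With $z=\xi_{k+1}$ and $l=k'-k-1$, we have
$$\xi_{k'}'=Df_c^l(z)\Big(2\xi_k\xi_k'+\sum_{j=0}^lDf_c^j(z)^{-1}\Big).$$
So (A1) gives

$$|\xi_{k'}'|\ge\frac{\kappa|\xi_k\xi_k'|}{R+\xi_k^2}.\tag{A3}$$

Call a time $j$ *deep* for $c$ if $|\xi_j(c)|<K_0R$. By (A2) and (A3), if $|\xi_j'|\ge1/R$ at a visit that is not deep, then the parameter derivative at the next visit is at least five times as large.

*Avoiding deep times.* Take $K=\max(K_0,1/\kappa,5K_0/(\kappa\eta))$, and let $R$ be small enough that $2K_0R<\delta_0$. We construct nested compact intervals $I_i\subset I$, increasing times $k_i$, and continuous functions $u_i\ge1/R$ on $I_i$ with $\int_{I_i}u_i\ge5K_0R$. For every $c\in I_i$ they will satisfy:

- no time in $[k,k_i]$ is deep;
- if $j>k_i$ is a visit and no time in $[k_i,j)$ is deep, then $|\xi_j'(c)|\ge u_i(c)$.

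By (4), (A3) and the fivefold growth just noted, we can start with $I_0=I$, $k_0=k$ and $u_0=\kappa K/R$.

If no parameter in $I_i$ has a deep time after $k_i$, we stop. Otherwise, let $j>k_i$ be the least time that is deep for some parameter in $I_i$. Suppose that $|\xi_j|<2K_0R$ throughout $I_i$. Then $|\xi_j'|\ge u_i$ throughout $I_i$, so $\xi_j(I_i)$ has length at least $5K_0R$, which is impossible.

Hence $|\xi_j|$ maps some compact subinterval $I_{i+1}$ onto $[K_0R,2K_0R]$. Put $k_{i+1}=j$ and $u_{i+1}=5|\xi_j'|$. Then $u_{i+1}\ge5u_i$ and $\int_{I_{i+1}}u_{i+1}\ge5K_0R$. Both listed properties persist, the second by the fivefold growth.

Whether or not the construction stops, a parameter common to all the $I_i$ has no deep time from $k$ onward. The orbit of $\xi_k$ at this parameter stays away from $0$ and has unbounded derivatives. By the criterion of Section 2, the parameter lies in $\mathcal M$. ∎
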